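\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\spec}{Spec}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Perfect powers which are sums of two coprime cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that $x^3+y^3=z^n$ has no solution in non-zero coprime integers for any $n\ge3$. This is Beal's conjecture in signature $(3,3,n)$. The proof attaches to a solution an elliptic surface, and from it a three-dimensional Galois representation over $\Q(\sqrt{-3})$. As an application, on every twisted Fermat cubic the denominator of three times a non-torsion rational point is not an $l$th power for any prime $l\ge17$.
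\end{abstract}

\maketitle

\section{Introduction}

Take a cube-free integer $d$ and a rational point $P$ of infinite order on the twisted Fermat cubic
\[
C: u^3+v^3=d,
\]
with $[1,-1,0]$ as origin. Its multiples
\[
mP=\left(\frac{U_m}{W_m},\frac{V_m}{W_m}\right),\qquad \gcd(U_m,V_m,W_m)=1,\quad W_m>0,
\]
define an elliptic divisibility sequence $(W_m)$. Reynolds \cite{Rey} proved that it contains finitely many perfect powers when $W_1>1$, and asked for results about these powers which do not depend on $d$ and $P$.

Already the second term leads to a well-known problem. Up to sign and a possible factor of $3$, the quotient $W_2/W_1$ is $U_1^3-V_1^3$. So one has to decide when a sum of two coprime cubes is a perfect power, or three times one.

\subsection{Sums of two cubes}
Beal's conjecture predicts that
\begin{equation}\label{beal}
x^3+y^3=z^n,\qquad xyz\ne0,\quad \gcd(x,y)=1
\end{equation}
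has no integer solutions for $n\ge3$. The case $n=3$ goes back to Euler. Darmon and Granville \cite{DG} proved finiteness for each $n>3$ and gave a Frey curve. With that curve Kraus \cite{Kraus} treated the primes $17\le n<10^4$. Bruin \cite{Bruin} treated $n=4,5$, and Dahmen \cite{Dahmen} treated $n=7,11,13$. Chen and Siksek \cite{CS} reached $n\le10^9$ and a set of primes of density about $0.628$. Freitas \cite{Freitas} added the odd primes $n\equiv2\bmod3$, raising the density to about $0.844$. To our knowledge the remaining primes were open. We prove:

\begin{thm}\label{main}
Equation \eqref{beal} has no integer solutions for any $n\ge3$.
\end{thm}

For a prime exponent $l\ge17$, Kraus showed that a solution must have $3\mid z$. The new result is therefore the following.

\begin{thm}\label{three}
Let $l\ge17$ be prime and $j\ge0$. If $x,y$ are coprime integers and
\[
x^3+y^3=3^jz^l
\]
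for a non-zero integer $z$, then $3^8\nmid x^3+y^3$. In particular $3\nmid z$, and there are no such solutions when $j=1$ or $j\ge8$.
\end{thm}

Proofs of the $abc$ conjecture have recently been announced (see the accounts in \cite{abc1,abc2}). That conjecture leaves finitely many solutions to \eqref{beal} with $n\ge4$, but does not say that there are none. It is not used here.

The obstacle in earlier work is the identity $2^3+1^3=3^2$. Its Frey curve gives the very newform to which level lowering sends a solution with $3\mid z$. We get round it by attaching to a solution $(a,b)$ the elliptic surface
\begin{equation}\label{surface}
X_{a,b}: y^2+(t^3+3a)xy+(a^3+b^3)y=x^3 .
\end{equation}
An eigenspace in its second cohomology is a three-dimensional $l$-adic representation over $\Q(\sqrt{-3})$, whose reduction is unramified outside $3l$. When $3^8\mid a^3+b^3$ its monodromy at $3$ is a single Jordan block. We lift the reduction with no further ramification, pass to a $3$-adic companion of the lift, and rule that out by discriminant bounds.

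Several ingredients are borrowed. The use of hypergeometric families in place of Frey curves is Darmon's idea \cite{Darmon}, developed there in rank two. Three-dimensional representations were cut out of elliptic surfaces by van Geemen and Top \cite{vGT}. Lifting and then changing the prime is the strategy of Khare and Wintenberger \cite{KW0}, made available in higher dimension by \cite{BLGGT,BG}. The use of discriminant bounds goes back to Tate \cite{Tate}. The proof of Theorem \ref{three} needs no machine computation.

\subsection{Uniformness}
Every $W_m$ with $m>1$ has a primitive divisor \cite{EIS}. For perfect powers, the uniform results in \cite{Rey} require $W_1$ to be even and restrict the reduction of $P$. The later finiteness theorem of Nowroozi and Siksek \cite{NS}, for Weierstrass equations, also needs a non-integral point. The next theorem applies to every $d$ and $P$, integral points included.

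\begin{thm}\label{uniform}
Suppose that $W_m$ is an $l$th power for a prime $l\ge17$. Then $3\nmid m$, and either $m$ is odd or $W_{m/2}$ is even. In particular, if $dW_1$ is odd then $\gcd(m,6)=1$.
\end{thm}

\section{Properties of the sequence $(W_m)$}

This section is needed only for Theorem \ref{uniform}. Fix $n$ and write $U,V,W$ for $U_n,V_n,W_n$. They are pairwise coprime because $d$ is cube-free. Also $UV(U^6-V^6)\ne0$ because $nP$ has infinite order.

\begin{lem}\label{double}
We have $W_{2n}=W|U^3-V^3|/\gcd(3,U-V)$, and $\gcd(W,U^3-V^3)$ divides $2$.
\end{lem}

\begin{proof}
The tangent at $nP$ meets $C$ again at
\[
[\,U(U^3+2V^3),\ -V(2U^3+V^3),\ W(U^3-V^3)\,].
\]
The first two coordinates are $UV^3$ and $-U^3V$ modulo $W$. They are $3UV^3$ and $-3U^3V$ modulo $U^3-V^3$. This determines the cancellation. Finally, $U^3-V^3\equiv2U^3\bmod W$.
\end{proof}

\begin{lem}\label{triple}
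Put $R=U^6+U^3V^3+V^6$. Then $R$ is coprime to $UVW$, and
\[
W_{3n}=3|UV|WR/h,
\]
where $h$ is a power of $3$ which equals $1$ unless $U\equiv V\bmod3$.
\end{lem}

\begin{proof}
The first claim follows from $R=(dW^3)^2-(UV)^3$. Up to the order of its first two coordinates, $3nP$ is
\[
[\,U^9+6U^6V^3+3U^3V^6-V^9,\ -U^9+3U^6V^3+6U^3V^6+V^9,\ 3UVWR\,].
\]
The first two coordinates have sum $9U^3V^3(U^3+V^3)$. The first is coprime to $UV(U^3+V^3)$ and is congruent to $U-V$ modulo $3$.
\end{proof}

\begin{lem}\label{parity}
If $dW_1$ is odd then $W_m$ is even exactly when $3\mid m$.
\end{lem}

\begin{proof}
The cubic is smooth modulo $2$, where it has three points. Only the origin has last coordinate $0$.
\end{proof}

\section{Properties of fields ramified only above $3$}\label{fields}

From now on $\omega$ is a primitive cube root of unity and
\[
K=\Q(\omega),\qquad \pi=\omega-1,\qquad F=K_\pi=\Q_3(\omega).
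\]
Thus $\pi^2=-3\omega$ and $K$ has class number one. The absolute Galois group of a field $L$ is written $G_L$, and $\epsilon$ is the cyclotomic character. Ramification groups are taken in the upper numbering \cite[Chapter IV]{Serre}. Bounds of the following kind are known in greater generality \cite{Abr}; we give a direct proof.

\begin{lem}\label{breaks}
Let $H$ be a finite quotient of $G_F$ of exponent dividing $3$ and nilpotency class at most $2$. Then
\[
H^\nu\subset[H,H]\ \ (\nu>3),\qquad |H^\nu|\le3\ \ (\nu>10/3),\qquad H^\nu=1\ \ (\nu>11/3).
\]
\end{lem}

\begin{proof}
We recall a fact from Kummer theory. Let $F'/F$ be finite, with absolute ramification index $e$. Then $F'(\sqrt[3]{\gamma})/F'$ has no ramification break above $3e/2$. If $\gamma-1$ has valuation at least $i$, where $1\le i<3e/2$, it has no break above $3e/2-i$. Taking $F'=F$ proves the first claim.

The $\F_3$-space $S=F^\times/F^{\times3}$ has dimension $4$, and the Hilbert symbol is a symplectic form on it. We may take $H$ to be the largest quotient of $G_F$ of the stated kind. Then $H/[H,H]$ is dual to $S$, and commutators embed the dual of $[H,H]$ in $\bigwedge^2S$. This embedding is not onto. Otherwise $H$ would be the free group of exponent $3$ and class $2$ on four generators. Every pair of cubic characters would then lift to the Heisenberg group of order $27$, and all Hilbert symbols would vanish. Hence $|[H,H]|\le3^5$.

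Let $\alpha,\beta\in F^\times$ be independent in $S$, with trivial Hilbert symbol. Put $F'=F(\sqrt[3]\alpha)$ and let $\sigma$ generate $\gal(F'/F)$. Choose $\eta\in F'$ of norm $\beta$ and put $\gamma=\sigma\eta/\eta$. Then $\sigma\gamma/\gamma=\beta/(\sigma\eta)^3$. So the Galois closure of $F'(\sqrt[3]\gamma)$ over $F$ is
\[
F_{\alpha,\beta}=F'(\sqrt[3]\beta,\sqrt[3]\gamma),
\]
and it is non-abelian of degree $27$. The extension of $\sigma$ which fixes $\sqrt[3]\beta$ and multiplies $\sqrt[3]\gamma$ by $\sqrt[3]\beta/\sigma\eta$ has order $3$. Thus $\gal(F_{\alpha,\beta}/F)$ has exponent $3$ and is a quotient of $H$. The resulting character of $[H,H]$ is $\pm\alpha\wedge\beta$.

If $F'/F$ is unramified then $F_{\alpha,\beta}/F$ has no break above $3$. Otherwise let $i$ be the break of $F'/F$. Then $\gamma-1$ has valuation at least $i$, so $F'(\sqrt[3]\gamma)/F'$ has no break above $9-i$. For $\nu>i$ we have $G_F^\nu=G_{F'}^{i+3(\nu-i)}$. As $G_F^\nu$ is normal, it follows that
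\begin{equation}\label{heis}
G_F^\nu\ \text{ fixes }\ F_{\alpha,\beta}\quad\text{when }\nu>3+i/3 .
\end{equation}

Write $S$ additively. Let $e_0$ be the class of an element of $1+\pi^3\mathcal O_F$ giving the unramified cubic extension, and let $e_1$ be the class of $4$. These are independent, and the orthogonal complement of $e_0$ consists of the classes of units. Complete them to a symplectic basis in which $(e_0,e_3)=(e_1,e_2)=1$ and the other pairs are orthogonal. Then $e_2$ is the class of a unit. The five pairs
\[
(e_0,e_1),\quad(e_0,e_2),\quad(e_1,e_3),\quad(e_0+e_1,e_2-e_3),\quad(e_2,e_3)
\]
have trivial symbol and independent exterior products. They therefore give a basis of the dual of $[H,H]$. In the first four, $F'/F$ is unramified or has $i=1$. In the last, $i\le2$. Now apply \eqref{heis}.
\end{proof}

\begin{thm}[Odlyzko, Poitou]\label{odl}
A totally imaginary number field of degree $n$ and discriminant $\Delta$ satisfies
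\[
\tfrac1n\log|\Delta|>3.108-7n^{-2/3}.
\]
\end{thm}

\begin{proof}
This weakens the unconditional bound $\gamma+\log4\pi-6.860404\,n^{-2/3}$ of \cite{Poitou}, in which $\gamma$ is Euler's constant.
\end{proof}

\begin{prop}\label{threegroup}
Let $L/K$ be a finite Galois extension unramified outside $\pi$. Suppose that a decomposition group $H$ above $\pi$ has exponent dividing $3$ and class at most $2$. Then $G=\gal(L/K)$ is a $3$-group.
\end{prop}

\begin{proof}
After passing to a quotient we may assume that $G$ has no non-trivial normal $3$-subgroup, and we must show that $G=1$. The field $L$ has degree $2|G|$ and root discriminant $3^{(1+\delta)/2}$, where
\[
\delta=\int_{-1}^\infty\left(1-\frac1{|H^\nu|}\right)d\nu
\]
is the $\pi$-adic valuation of the different of $L/K$. We bound $\delta$ by Lemma \ref{breaks}. If $|H|\le9$ then $H$ is abelian and $\delta\le4(1-1/|H|)$. If $|H|=27$ then $|[H,H]|\le3$ and $\delta\le\frac{14}3-\frac4{27}-\frac29$. In all cases $\delta\le\frac{14}3-\frac19$. Theorem \ref{odl} now gives the last row of this table.
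\[
\begin{array}{c|ccccc}
|H| & 1 & 3 & 9 & 27 & \ge81\\ \hline
\delta\le & 0 & 8/3 & 32/9 & 116/27 & 41/9\\
|G|\le & 2 & 8 & 19 & 104 & 693
\end{array}
\]
In the first column $L/K$ is abelian and unramified, so $G=1$. In the next three $[G:H]\le3$, so $G$ has a non-trivial normal Sylow $3$-subgroup, contrary to assumption. In the last $[G:H]\le8$, so there are at most $7$ Sylow $3$-subgroups. The kernel of the action of $H$ on them lies in their intersection, which is trivial. Hence $H$ embeds in $S_7$, and this is impossible as $81\nmid7!$.
\end{proof}

\begin{cor}\label{red}
Let $r:G_K\to\GL_3(\bar\Q_3)$ be continuous and unramified outside $\pi$. Suppose that $r|_{G_F}$ is upper triangular with diagonal $\psi,\psi\epsilon^{-1},\psi\epsilon^{-2}$ for some character $\psi$. Then $r$ itself has this form.
\end{cor}

\begin{proof}
Choose a stable lattice and let $\Gamma$ be the projective image of $r$. Since $\epsilon\equiv1\bmod3$ on $G_K$, the image of $G_F$ in the reduction of $\Gamma$ is unipotent. Unipotent subgroups of $\GL_3(\bar\F_3)$ have exponent dividing $3$ and class at most $2$. By Proposition \ref{threegroup}, $\Gamma$ is a pro-$3$ group.

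A proper closed subgroup of a pro-$3$ group lies in a normal subgroup of index $3$, and $K$ has no unramified cyclic cubic extension. So $G_F$ maps onto every pro-$3$ quotient of $G_K$ which is unramified outside $\pi$. Applied to $\Gamma$, this shows that $r$ is upper triangular, say with diagonal $\psi_0,\psi_1,\psi_2$. Applied to the image of $\psi_i\epsilon^i/\psi_0$, it shows that this character is trivial.
\end{proof}

\section{The modular approach in dimensions two and three}

Fix a prime $l\ge17$, an embedding $K\subset\bar\Q_l$ and a complex conjugation $c\in G_\Q$. All representations are continuous and ramified at finitely many primes. A bar denotes semisimplified reduction. Frobenius elements are geometric, and $\epsilon^{-1}$ has Hodge--Tate weight $1$.

We use the theory of Fontaine and Laffaille \cite{FL} at the primes above $l$, with all weights in $[-4,4]$. A subquotient of the reduction of a crystalline representation has a multiset of \emph{weights} at each embedding of the base field. For the whole reduction these are the Hodge--Tate weights. They are additive in exact sequences and behave as expected under twists and determinants. The characters of tame inertia have the weights as the base-$l$ digits of their exponents, taken with respect to the inverse of a fundamental character.

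For $m\equiv n\bmod3$, let $\theta_{m,n}$ be the mod $l$ character of $G_K$ attached to the Hecke character
\[
(\alpha)\longmapsto\alpha^m\bar\alpha^n\qquad(\alpha\equiv1\bmod\pi).
\]
It has weights $(m,n)$ at the two embeddings of $K$, is unramified outside $3l$, and is tame at $\pi$. Its conjugate by $c$ is $\theta_{n,m}$, and $\theta_{n,n}=\bar\epsilon^{\,-n}$.

\begin{lem}\label{chars}
Let $\xi:G_K\to\bar\F_l^\times$ be unramified outside $3l$, tame at $\pi$, and of weights $(m,n)$. Then $m\equiv n\bmod3$ and $\xi=\theta_{m,n}$. If $\xi$ is unramified at $\pi$ then $m\equiv n\bmod6$.
\end{lem}

\begin{proof}
View $\xi$ as an id\`ele class character and evaluate it at the units $\omega$ and $-1$. This gives the congruences. The character $\xi/\theta_{m,n}$ has conductor dividing $\pi$, and the ray class group modulo $\pi$ is trivial.
\end{proof}

\begin{prop}\label{levellow}
Let $E/\Q$ be an elliptic curve with a rational point of order $2$, conductor $N$ and minimal discriminant $\Delta$. Remove from $N$ the primes $p\,\|\,N$ with $l\mid\ord_p(\Delta)$ to obtain $N_0$. Then $E[l]$ arises from a newform $\sum c_nq^n$ of weight $2$ on $\Gamma_0(N_0)$. If this newform is rational then, for every prime $p$ including $l$,
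\[
c_p\equiv\begin{cases}a_p(E)\bmod l&\text{if }p\nmid N,\\ \pm(p+1)\bmod l&\text{if }p\,\|\,N\text{ and }p\nmid N_0.\end{cases}
\]
\end{prop}

\begin{proof}
There is no rational cyclic isogeny of degree $2l$ \cite{Mazur,Kenku}, so $E[l]$ is irreducible. Apply modularity \cite{Wiles,BCDT}, level lowering \cite{Ribet} and the refinement in \cite{KO}.
\end{proof}

\begin{prop}\label{serre}
No odd irreducible representation $G_\Q\to\GL_2(\bar\F_l)$ is unramified outside $3l$, tame at $3$, and of weights $\{0,1\}$ or $\{0,2\}$.
\end{prop}

\begin{proof}
The dual would have Serre weight $2$ or $3$, conductor dividing $9$, and character of conductor dividing $3$. By the theorem of Khare and Wintenberger \cite{KW} it would arise from a cusp form of weight $2$ or $3$ on $\Gamma_0(9)\cap\Gamma_1(3)$. This group is conjugate to $\Gamma(3)$, which has no non-zero cusp forms of weight below $4$.
\end{proof}

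Call $\rho:G_K\to\GL_3(\bar\Q_l)$ \emph{admissible} if:
\begin{itemize}
\item it is crystalline above $l$, with Hodge--Tate weights $\{0,1,2\}$ at both embeddings of $K$;
\item there is a perfect symmetric pairing such that
\begin{equation}\label{pol}
\langle\rho(g)x,\rho(cgc)y\rangle=\epsilon(g)^{-2}\langle x,y\rangle\qquad(g\in G_K).
\end{equation}
\end{itemize}
In the language of \cite{BLGGT}, such a $\rho$ is regular algebraic, polarized and totally odd. By Lemma 1.4.3 there it is potentially diagonalizable. We call a three-dimensional representation \emph{Steinberg at $\pi$} if the monodromy operator $N$ of its Weil--Deligne representation at $\pi$ satisfies $N^2\ne0$. Ramified twists are allowed.

\begin{thm}[\cite{BLGGT,BG}]\label{lift}
Let $\rho$ be admissible. Suppose that $\bar\rho$ is unramified outside $3l$ and irreducible on $G_{K(\zeta_l)}$. Then $\bar\rho$ has an admissible lift $r$, unramified outside $3l$, such that $r|_{G_F}$ and $\rho|_{G_F}$ lie on a common irreducible component of the framed deformation space of $\bar\rho|_{G_F}$.
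\end{thm}

\begin{proof}
Theorem 4.3.1 of \cite{BLGGT} gives such lifts when the ramified primes split in the CM field, and Bellovin and Gee \cite[Section 5]{BG} removed the splitting hypothesis. As $3$ ramifies in $K$, we recall how these results combine.

By \eqref{pol}, $\rho$ extends to an odd homomorphism from $G_\Q$ to the group $\mathcal G_3$ of \cite[Section 1.1]{BLGGT}. Consider the deformations of its reduction which have the same multiplier and are unramified outside $3l$. Require them to lie on a fixed component through $\rho$ of the local deformation space at $3$, and of the crystalline one at $l$. Their universal ring $R$ has Krull dimension at least one \cite[Theorem B and Section 5.1]{BG}.

By \cite[Theorem 4.5.1]{BLGGT}, $\rho$ becomes automorphic over a CM field $M$ which is linearly disjoint over $K$ from the field cut out by $\bar\rho\oplus\bar\epsilon$. After a soluble extension, the primes above $3l$ are split over the maximal real subfield of $M$. By \cite[Theorem 4.4.1]{BLGGT}, $\bar\rho|_{G_M}$ has an automorphic lift which is unramified outside $3l$ and lies on the local components obtained from ours by restriction. The corresponding deformation ring over $M$ is finite over $\Z_l$, by Thorne's theorem \cite[Theorem 2.3.2]{BLGGT}. So $R$ is finite over $\Z_l$ \cite[Lemma 1.2.3]{BLGGT}. It therefore has a $\bar\Q_l$-point, which gives $r$.
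\end{proof}

\begin{thm}[\cite{BLGGT,Car1,Car2}]\label{system}
Let $r$ be admissible, with $\bar r$ irreducible on $G_{K(\zeta_l)}$. Then there is a representation $r_3:G_K\to\GL_3(\bar\Q_3)$ which is de Rham at $\pi$, with Hodge--Tate weights $\{0,1,2\}$ at both embeddings, and has the following property. At every finite prime of $K$, the Frobenius-semisimple Weil--Deligne representations of $r$ and $r_3$ are pure, and they correspond under a fixed isomorphism $\bar\Q_l\cong\bar\Q_3$.
\end{thm}

\begin{proof}
By \cite[Theorems 4.5.1 and 5.5.1]{BLGGT}, $r$ is automorphic and irreducible over a Galois CM extension $M/K$, and lies in a compatible system. Let $r_3$ be the $3$-adic member given by the isomorphism. For a prime $\p$ of $K$, let $M'$ be the decomposition field of a prime of $M$ above it. Then $M/M'$ is soluble, so $r|_{G_{M'}}$ and $r_3|_{G_{M'}}$ come from one cuspidal polarized automorphic representation \cite[Lemma 2.2.2]{BLGGT}. Since $K_\p$ is a completion of $M'$, the claims at $\p$ follow from purity and local--global compatibility. These are proved in \cite{Car1} away from the coefficient characteristic and in \cite{Car2} at it.
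\end{proof}

The next result plays the part of a level with no newforms.

\begin{cor}\label{none}
There is no admissible $\rho$, Steinberg at $\pi$, such that $\bar\rho$ is unramified outside $3l$ and irreducible on $G_{K(\zeta_l)}$.
\end{cor}

\begin{proof}
Suppose that there is, and take $r$ and $r_3$ from Theorems \ref{lift} and \ref{system}. On the component containing $\rho|_{G_F}$ and $r|_{G_F}$, the locus $N^2\ne0$ is open and non-empty. There a Frobenius lift has eigenvalues of the form $\alpha,3\alpha,9\alpha$. This last condition is closed, so it holds for $r$. Purity then forces $N^2\ne0$ for $r$. Hence $r_3$ is Steinberg at $\pi$. It is unramified at all other primes, including those above $l$, where $r$ is crystalline.

After a finite order twist, $r_3|_{G_F}$ is semistable. The slopes of its $(\varphi,N)$-module differ successively by $1$ and sum to $3$, so they are $0,1,2$. The submodules $\ker N$ and $\ker N^2$ have Newton numbers $0$ and $1$, and Hodge numbers at least $0$ and $1$. By weak admissibility equality holds, so both come from subrepresentations. The three graded characters have Hodge--Tate weights $0,1,2$, and their Weil--Deligne representations are those of $\psi,\psi\epsilon^{-1},\psi\epsilon^{-2}$, where $\psi$ is the first. They are thus equal to these characters.

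By Corollary \ref{red}, the eigenvalues of Frobenius on $r_3$ at any other prime $\p$ have the form $\beta,\beta\,\mathrm N\p,\beta\,\mathrm N\p^2$. This contradicts purity.
\end{proof}

For the rest of this section, $a$ and $b$ are coprime integers such that
\begin{equation}\label{hyp}
D=a^3+b^3\ne0,\qquad 3^8\mid D,\qquad l\mid\ord_p(D)\ \text{ for all primes }p\ne3 .
\end{equation}
In particular $3\mid a+b$, $3\nmid ab$, and $a,b,D$ are pairwise coprime.

\subsection{A Frey curve}
A twist of the curve used in \cite{DG,Kraus} supplies two preliminary facts.

\begin{lem}\label{curve}
We have $l\nmid D$ and $a^3\equiv b^3\not\equiv0\bmod7$.
\end{lem}

\begin{proof}
Consider
\[
E:y^2=x^3+(a-b)x^2+\tfrac13(a^2-ab+b^2)x,
\]
whose invariants are
\[
\Delta=-16D^2/27,\qquad c_4=-16ab,\qquad c_6=32(a^3-b^3).
\]
At odd primes this equation is minimal and semistable. If $D$ is odd then $\ord_2(\Delta)=4$. If $D$ is even then $2^l\mid D$ and $\ord_2(c_6)=6$, so over $\Q_2$ the curve is the quadratic twist of a Tate curve by a unit. In both cases the conductor exponent at $2$ is at most $4$. Hence $N_0\mid48$ in Proposition \ref{levellow}.

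There are two newforms of level dividing $48$, attached to the curves $y^2=x^3\mp x^2+x$. Both have $c_7=0$, and $c_p$ even for all $p>3$. If $l\mid D$ then $c_l\equiv\pm1\bmod l$, and the Hasse bound gives $c_l=\pm1$, which is odd. If $7\mid D$ then $l\mid8$. So neither prime divides $D$, and $a_7(E)=0$. If $7\mid ab$ then $E$ has $j$-invariant $0$ modulo $7$ and is ordinary there, a contradiction. Thus $a^3$ and $b^3$ are each $\pm1$ modulo $7$, with non-zero sum.
\end{proof}

Interchanging $a$ and $b$ if necessary, we assume from now on that $l\nmid b$.

\subsection{A Frey surface}
Let $R$ be a Noetherian domain, $s\in R[t]$ a monic cubic, and $w\in R^\times$. Consider the Weierstrass surface over $\mathbb P^1_R$ given by
\begin{equation}\label{family}
y^2+s(t)xy+wy=x^3 .
\end{equation}
Its discriminant is $w^3(s^3-27w)$. Near $\tau=1/t=0$ we use the equation
\[
y^2+\tau^3s(1/\tau)xy+w\tau^9y=x^3 .
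\]

\begin{lem}\label{smooth}
Suppose that $s'$ and $s^3-27w$ have no common zero at any geometric point of $\spec R$. Then \eqref{family} has a resolution $X(s,w)$ which is smooth and projective over $R$. It changes only the fibre at $t=\infty$, which becomes a cycle of $27$ lines, and it commutes with base change.
\end{lem}

\begin{proof}
A singular point with $t$ finite is singular on its fibre, so $s^3=27w$ there. It also satisfies $s'xy=0$. The affine points with $xy=0$ are $(0,0)$ and $(0,-w)$, where the $y$-derivative is $\pm w$. So there is no such singular point.

At $\tau=0$ the fibre is $y^2+xy=x^3$, which has an ordinary node in every characteristic. The discriminant is a unit times $\tau^{27}$, so \'etale locally at the node the surface is $XY=\tau^{27}$. Blowing up the singular section thirteen times resolves it.
\end{proof}

Suppose that $s$ is invariant under a substitution $g:t\mapsto\omega t+\mu$ with $\mu\in R$. Then $g$ acts on $X=X(s,w)$, fixing $x$ and $y$. Over a field of characteristic other than $l$, write $H^2(X)_\omega$ for its $\omega$-eigenspace on the geometric cohomology $H^2(X,\bar\Q_l)$.

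\begin{lem}\label{trace}
Let $k$ be a finite field over $\Z[\omega,1/3l]$, and let $X=X(t^3+A,w)$ be as in Lemma \ref{smooth}, with $R=k$. The trace of Frobenius on $H^2(X)_\omega$ is
\[
\sum_{\substack{x_1,x_2,x_3\in k\\ x_1x_2x_3=w}}\chi(x_1+x_2+x_3-A).
\]
Here $\chi(0)=0$, and $\chi$ is the cubic residue character of $k$ or its inverse, the choice being the same for all $k$.
\end{lem}

\begin{proof}
Apply the Lefschetz formula to Frobenius composed with $1,g,g^2$. The surface has no odd cohomology, and $g$ acts trivially on $H^0$ and $H^4$. It is the identity on the nodal Weierstrass fibre at infinity, so it preserves each of the $27$ lines and acts trivially on the cohomology of that fibre. Thus the fibres at $t=0,\infty$ contribute nothing. The trace is therefore $\sum_{s\in k}\chi(s-A)\,\#E_s(k)$, where $E_s$ is the projective curve $y^2+sxy+wy=x^3$.

Apart from the origin, $(0,0)$ and $(0,-w)$, the points of $E_s$ correspond under $(x_1,x_2,x_3)=(-y/x,-w/x,x^2/y)$ to the triples with sum $s$ and product $w$. The three omitted points contribute $3\sum_s\chi(s-A)=0$.
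\end{proof}

To see what happens at $3$ we need a family which remains smooth in characteristic $3$. We use the standard deformation of an Artin--Schreier cover to a Kummer cover \cite{SOS}. Put
\[
s_0(t)=\frac{(1+\pi t)^3-1}{\pi^3}\in\Z[\omega][t],\qquad \lambda=-27\pi^9w .
\]
Then $s_0$ is monic and invariant under $g:t\mapsto\omega t+1$, and $s_0'=-\omega^2(1+\pi t)^2$. In characteristic $3$ this derivative has no zero. In other characteristics $s_0^3-27w$ takes the value $-\pi^{-9}(1-\lambda)$ at its zero. So Lemma \ref{smooth} applies over
\[
B=\spec\Z[\omega]\left[\frac1l,\,w,\,\frac1{w(1-\lambda)}\right],
\]
and the spaces $H^2(X(s_0,w))_\omega$ form a lisse sheaf $\mathcal H$ on $B$.

\begin{lem}\label{mono}
The sheaf $\mathcal H$ has rank $3$. Let $w\in K$ satisfy $w(1-\lambda)\ne0$, and let $\p\nmid l$ be a prime of $K$.
\begin{enumerate}[\rm(i)]
\item If $n=\ord_\p(w)>0$, then the image of inertia at $\p$ on the stalk $\mathcal H_w$ is topologically generated by $\gamma^n$. Here $\gamma$ is unipotent with a single Jordan block and preserves a $G_K$-stable lattice. This includes the case $\p=(\pi)$.
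\item If $\p\nmid3$ and $\ord_\p(1-\lambda)$ is a positive multiple of $3$, then $\mathcal H_w$ is unramified at $\p$.
\end{enumerate}
\end{lem}

\begin{proof}
First restrict $\mathcal H$ to a finite field $k$ of order $q\equiv1\bmod9$. Since $s_0=(t+\pi^{-1})^3-\pi^{-3}$, Lemma \ref{trace} and a rescaling of the $x_i$ give the trace function
\[
T(\lambda)=\sum_{x_1x_2x_3=\lambda/27}\chi(1-x_1-x_2-x_3).
\]
Write $\mathfrak g$ for the Gauss sum with respect to a non-trivial additive character. Expanding $\chi$ in additive characters gives, for each character $\Lambda$ of $k^\times$,
\[
\sum_{\lambda\ne0}\Lambda(\lambda)T(\lambda)
=\frac{\Lambda(-27)\,\mathfrak g(\Lambda)^3\,\mathfrak g(\bar\chi\bar\Lambda^3)}{\mathfrak g(\bar\chi)}
=\frac{\Lambda(-1)\,\mathfrak g(\Lambda)^3\prod_{\eta^3=\chi}\mathfrak g(\bar\eta\bar\Lambda)}{q\,\chi(3)\,\mathfrak g(\bar\chi)} .
\]
The second equality is the Hasse--Davenport product formula.

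The last numerator is, up to sign, the Mellin transform of the trace function of Katz's hypergeometric sheaf with characters $(1,1,1)$ at $0$ and the three cube roots $\eta$ of $\chi$ at $\infty$ \cite[Section 8.2]{Katz}. The same computation holds over every finite extension of $k$, and $-q\chi(3)\mathfrak g(\bar\chi)$ is then raised to the degree of the extension. By \cite[Theorem 8.4.2]{Katz}, Katz's sheaf is geometrically irreducible of rank $3$. Its local monodromy at $0$ is a single unipotent Jordan block. At $1$ it is a tame pseudoreflection with determinant $\prod\eta=\chi$, and so has order $3$. By Chebotarev's theorem, $\mathcal H$ over $k$ is a constant twist of this sheaf and has the same properties.

Now let $\mathcal O$ be the ring of integers in the completed maximal unramified extension of $K_\p$. Let $\kappa$ be the coordinate $w$ or, if $\p\nmid3$, the coordinate $1-\lambda$. Then $\mathcal H$ is lisse on $\spec\mathcal O[[\kappa]][1/\kappa]$. By Abhyankar's lemma \cite[Expos\'e XIII, Section 5]{SGA}, the connected finite \'etale covers of this scheme are obtained by extracting roots of $\kappa$ of order prime to $\p$. So the monodromy of $\mathcal H$ there is topologically generated by one element $\gamma$, which generates the local monodromy at $\kappa=0$ in both the generic and the special fibre. In particular, the local monodromies found over $k$ are those in characteristic $0$, and hence those at every such $\p$. When $\kappa$ is specialized to an element of valuation $n>0$, inertia maps onto the closed subgroup generated by $\gamma^n$. This proves (i) and (ii).
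\end{proof}

The Frey surface \eqref{surface} is $X_{a,b}=X(t^3+3a,D)$. At $t=0$ we have $s^3-27D=-27b^3$, so it is smooth and projective over $\Z[1/3bD]$. Let $\rho$ be the representation of $G_K$ on $H^2(X_{a,b})_\omega$.

\begin{prop}\label{frey}
The representation $\rho$ has the following properties.
\begin{enumerate}[\rm(i)]
\item It is three-dimensional and Steinberg at $\pi$. Inertia at $\pi$ acts by a character of order dividing $3$ times a unipotent representation.
\item Its reduction $\bar\rho$ is unramified outside $3l$.
\item It is admissible.
\item The cubes of its traces of Frobenius at the two primes above $7$ are $27(19+18\omega)$ and $27(19+18\omega^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Substituting $-\sqrt[3]{3a}\,(1+\pi t)$ for $t$ turns $t^3+3a$ into $-3a\pi^3s_0(t)$. After scaling $x$ and $y$, this identifies $X_{a,b}$ with $X(s_0,w)$ over $K(\sqrt[3]{3a})$, where
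\[
w=-\frac{D}{27\pi^9a^3},\qquad \lambda=\frac D{a^3},\qquad 1-\lambda=-\frac{b^3}{a^3}.
\]
The identification commutes with $g$, and its Galois conjugates differ by powers of $g$. So $\rho$ is the twist of $\mathcal H_w$ by a character of $\gal(K(\sqrt[3]{3a})/K)$. Since
\[
\ord_\pi(w)=2\ord_3(D)-15>0,
\]
Lemma \ref{mono}(i) gives (i).

For (ii), let $\p\nmid3l$. If $\p\nmid bD$ then the surface has good reduction. Otherwise $\p\nmid a$, so the twist is unramified at $\p$. If $\p\mid b$, apply Lemma \ref{mono}(ii). If $\p\mid D$ then $l\mid\ord_\p(w)$ by \eqref{hyp}, and $\gamma^l$ reduces to the identity in Lemma \ref{mono}(i).

For (iii), $\rho$ is crystalline because $l\nmid3bD$. The elliptic surface has Euler number $36$ and so geometric genus $2$. Its regular $2$-forms are spanned by
\[
\frac{dt\wedge dx}{2y+sx+D}\qquad\text{and}\qquad\frac{t\,dt\wedge dx}{2y+sx+D},
\]
on which $g$ acts by $\omega$ and $\omega^2$. Both non-trivial eigenspaces therefore have Hodge numbers $(1,1,1)$, which gives the Hodge--Tate weights. The cup product pairs these two eigenspaces perfectly. As $X_{a,b}$ is defined over $\Q$, the element $c$ interchanges them, and it preserves the cup product. So $\langle x,y\rangle=x\cup cy$ is perfect and symmetric, and satisfies \eqref{pol}.

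For (iv), Lemma \ref{curve} gives good reduction at $7$, with $D\equiv2a^3$. The number $n(s)$ of triples in $\F_7$ with product $2$ and sum $s$ is as follows.
\[
\begin{array}{c|ccccccc}
s&0&1&2&3&4&5&6\\ \hline
n(s)&9&3&3&6&3&6&6
\end{array}
\]
(Up to order the triples are $133$, $266$, $455$, $224$, $144$, $235$, $112$, $156$, $346$.) Put $\zeta=\chi(3)$, which is $\omega$ at one prime above $7$ and $\omega^2$ at the other. By Lemma \ref{trace} the trace is
\[
\chi(a)\sum_sn(s)\chi(s-3)=\chi(a)(6+15\zeta+9\zeta^2)=3\zeta\chi(a)(3+\zeta),
\]
and $(3+\zeta)^3=19+18\zeta$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{three}}

\begin{proof}[Proof of Theorem \ref{three}]
Suppose that $3^8\mid x^3+y^3$. Then $(a,b)=(x,y)$ satisfies \eqref{hyp}. Order the pair so that $l\nmid b$, and take $\rho$ from Proposition \ref{frey}. We will show that $\bar\rho$ is irreducible on $G_{K(\zeta_l)}$, which contradicts Corollary \ref{none}. There are three cases to exclude.

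\smallskip
\emph{Case 1: $\bar\rho$ is a sum of three characters.}
By Proposition \ref{frey}(i) and (ii), the ratio of any two of them is unramified outside $l$. Its weights $(m,n)$ satisfy $|m|,|n|\le2$, so $m=n$ by Lemma \ref{chars}. Hence
\[
\bar\rho=\xi\oplus\xi\bar\epsilon^{\,-1}\oplus\xi\bar\epsilon^{\,-2},
\]
with $\xi$ of weights $(0,0)$. The character $\xi^3$ is unramified everywhere, so it is trivial. At both primes above $7$, the cube of the trace of Frobenius therefore reduces to $57^3$. But by Proposition \ref{frey}(iv) the two cubes differ by $486(\omega-\omega^2)$, which is a unit at $l$.

\smallskip
\emph{Case 2: $\bar\rho=\xi\oplus\sigma$, with $\sigma$ irreducible of dimension $2$.}
We will extend a twist of $\sigma$ to $G_\Q$ and apply Proposition \ref{serre}.

First we transfer the pairing \eqref{pol} to $\sigma$. Work over a finite extension of $\Q_l$ with uniformizer $\varpi$. Take a stable lattice $L$ which is maximal subject to $L\subset L^\vee$. The dual $L^\vee$ is also stable. Let $n\ge0$ be least with $\varpi^nL^\vee\subset L$. Then $n\le1$, since otherwise $L+\varpi^{n-1}L^\vee$ would contradict maximality. So after adjoining $\sqrt\varpi$, the stable lattice $L+\sqrt\varpi L^\vee$ is self-dual. In its reduction, take a non-zero proper stable subspace and its orthogonal complement. One is a line affording $\xi$ and the other a plane affording $\sigma$, so they meet trivially. Thus $\xi$ and $\sigma$ each carry a perfect symmetric pairing satisfying \eqref{pol}.

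In particular $\xi\xi^c=\bar\epsilon^{\,-2}$, so $\xi$ has weights $(h,2-h)$ with $h\in\{0,1,2\}$. Put $\sigma_1=\sigma\otimes\xi^{-1}\theta$, where $\theta$ and an integer $k$ are given below.
\[
\begin{array}{c|c|c|c}
h&\text{weights of }\sigma\otimes\xi^{-1}&\theta&k\\ \hline
0&\{1,2\},\ \{-2,-1\}&\theta_{-1,2}&1\\
1&\{-1,1\},\ \{-1,1\}&\theta_{1,1}&2\\
2&\{-2,-1\},\ \{1,2\}&\theta_{2,-1}&1
\end{array}
\]
Then $\sigma_1$ has weights $\{0,k\}$ at both embeddings. It is unramified outside $3l$, and tame at $\pi$ by Proposition \ref{frey}(i). Lemma \ref{chars} gives $\det\sigma_1=\bar\epsilon^{\,-k}$. Since $\theta\theta^c=\bar\epsilon^{\,-k}$ as well,
\[
\langle\sigma_1(g)x,\sigma_1(cgc)y\rangle=\det\sigma_1(g)\,\langle x,y\rangle .
\]
Write $\langle x,y\rangle=\det(x,Jy)$. The last identity says that $J\sigma_1(cgc)=\sigma_1(g)J$, and symmetry says that $J$ has trace $0$. After scaling, $J^2=1$ and $\det J=-1$. Sending $c$ to $J$ extends $\sigma_1$ to an odd irreducible representation of $G_\Q$, unramified outside $3l$ and tame at $3$. It is contained in the representation induced from $\sigma_1$, and $K/\Q$ is unramified at $l$. So it is Fontaine--Laffaille with weights $\{0,k\}$, contrary to Proposition \ref{serre}.

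\smallskip
\emph{Case 3: $\bar\rho$ is irreducible, but reducible on $G_{K(\zeta_l)}$.}
The extension $K(\zeta_l)/K$ is cyclic of degree $l-1$. By Clifford theory, $3\mid l-1$ and $\bar\rho$ is induced from the cubic subextension. Hence
\[
\bar\rho\cong\bar\rho\otimes\bar\epsilon^{\,-(l-1)/3}.
\]
The characters of tame inertia above $l$ in $\bar\rho$ have all their digits in $\{0,1,2\}$. The twist adds $(l-1)/3$ to every digit, without carrying. This is impossible as $(l-1)/3>2$.

\smallskip
This proves that $3^8\nmid x^3+y^3$, and so $3\nmid z$ and $j<8$. Finally, if $3$ divides $x^3+y^3$ then so does $9$, which excludes $j=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to treat $n=4$ and odd primes $n$. The exponents $3,4,5,7,11,13$ are covered by Euler, Bruin \cite{Bruin} and Dahmen \cite{Dahmen}; see also \cite{CS}. For a prime $n\ge17$, Kraus \cite{Kraus} proved that every solution of \eqref{beal} has $3\mid z$. (His theorem is restated in the introduction of \cite{Freitas}. The modularity of elliptic curves which he assumed is proved in \cite{BCDT}.) Theorem \ref{three} with $j=0$ gives $3\nmid z$, so there is no solution.
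\end{proof}

\section{Proof of Theorem \ref{uniform}}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $W_m$ be an $l$th power. As $l$ is odd, signs can be absorbed into $l$th powers. We use the notation of Section 2.

Suppose that $m=2n$ with $W_n$ odd. By Lemma \ref{double},
\[
U^3+(-V)^3=z^l\quad\text{or}\quad U^3+(-V)^3=3z^l
\]
for a non-zero integer $z$. Theorem \ref{main} excludes the first equation and Theorem \ref{three} the second.

Now suppose that $m=3n$. By Lemma \ref{triple}, each of $U$, $V$ and $R$ is an $l$th power times a power of $3$. Put $a=U^3+2V^3$ and $b=V^3-U^3$. Then $ab\ne0$, $\gcd(a,b)=\gcd(3,U-V)$ and
\[
a^3+b^3=9V^3R .
\]
If $3\mid UV$, we may assume by symmetry that $3\mid V$. Then $3V$ is an $l$th power, so $3^8\mid a^3+b^3$, contrary to Theorem \ref{three}.

If $U\equiv V\bmod3$ then $3\nmid V$ and $\ord_3(R)=1$. So $(a/3)^3+(b/3)^3=V^3R/3$ is an $l$th power, contrary to Theorem \ref{main}.

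If $U\equiv-V\bmod3$ then $UV$ and $R$ are coprime $l$th powers, and
\[
(UV)^3+R=(U^3+V^3)^2 .
\]
Darmon and Merel \cite{DM} proved that $x^l+y^l=z^2$ has no solution in non-zero coprime integers for $l\ge5$. Hence $3\nmid m$.

The last assertion follows from Lemma \ref{parity}.
\end{proof}

\end{document}
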